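# Hydrodynamic limit of the ∇φ interface model in two media

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take a ∇φ interface with uniformly convex interaction in dimension $d\ge2$, and fill the half-spaces above and below height zero with two different media. We prove that under diffusive scaling its Langevin dynamics is governed, for all times, by a two-phase parabolic free boundary problem whose jump condition is the equilibrium Young law. This extends the hydrodynamic limit of Funaki and Spohn to two media, and is the dynamic counterpart of a theorem of Funaki and Sakagawa.

## 1 Introduction

Let $\mathbb T^d_N=(\mathbb Z/N\mathbb Z)^d$ with $d\ge2$, and let $\mathbb T^d$ be the unit torus. An *interface in two media* is a function $\varphi:\mathbb T^d_N\to\mathbb R$ with energy
$$\sum_{\langle xy\rangle}V(\varphi(x)-\varphi(y))+\sum_xQ(x/N)\,W(\varphi(x)).\tag{1.1}$$
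Here $V\in C^2(\mathbb R)$ is even, $V''$ is Hölder continuous, and $0<c_-\le V''\le c_+$. The function $Q:\mathbb T^d\to(0,\infty)$ is continuous. The self potential $W\in C^2(\mathbb R)$ is constant on $(-\infty,-1]$ and on $[1,\infty)$, and satisfies $W\ge\min\{W(-1),W(1)\}$. We put $A=W(1)-W(-1)$.

Given independent Brownian motions $\beta(x)$, the associated Langevin dynamics is
$$d\varphi_t(x)=\sum_{y\sim x}V'(\varphi_t(y)-\varphi_t(x))\,dt-Q(x/N)W'(\varphi_t(x))\,dt+\sqrt2\,d\beta_t(x),\tag{1.2}$$
and its macroscopic profile is $h^N(y,t)=N^{-1}\varphi_{N^2t}(\lfloor Ny\rfloor)$.

Physically, the interface pays an extra energy $AQ$ per site in the upper medium. The resulting force acts only in a microscopic layer around the *contact line*, where the interface passes from one medium to the other. Inside this layer the force, the noise and the lattice all act on the same scale. The question is how the contact line moves.

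We first recall what is known. For $W=0$, Funaki and Spohn [FSp] proved that $h^N$ converges to the solution of
$$\mathcal Lu:=\partial_tu-\operatorname{div}D\sigma(\nabla u)=0,$$
where $\sigma$ is the surface tension. Armstrong and Dario [AD] obtained a rate of convergence. For two media in equilibrium, Funaki and Sakagawa [FSa] proved a large deviation principle. When $A\ge0$ its rate is, up to a constant, the functional of Alt–Caffarelli–Friedman type [ACF]
$$\int\sigma(\nabla h)+AQ\,\mathbf 1_{\{h>0\}}.$$
One expects (1.2) to converge to the gradient flow of this functional, namely
$$\mathcal Lu=0\ \text{ in }\{u\ne0\},\qquad \Upsilon(\nabla^+u)-\Upsilon(\nabla^-u)=AQ\ \text{ on }\{u=0\}.\tag{1.3}$$
Here $\Upsilon(p)=p\cdot D\sigma(p)-\sigma(p)$, and $\nabla^\pm u$ are the gradients from the sides $\{\pm u>0\}$.

This is the problem of the dynamics in two media; see [Fu, §15]. To our knowledge it has remained open, even for quadratic $V$. For the Laplacian, (1.3) was derived from a deterministic reaction–diffusion equation by Caffarelli, Lederman and Wolanski [CLW], following the one-phase work [CV]. The closest stochastic result we know is due to Lacoin [La]. He obtained a one-phase free boundary limit for a one-dimensional polymer with infinitely strong pinning, where contacts never detach, and conjectured the limit for finite pinning.

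In this paper we derive (1.3) from (1.2). The proof rests on two ingredients.

- *A local rule for the contact line.* On boxes of polylogarithmic size, a contact line whose slopes violate Young's law moves within time $N^{o(1)}$, with overwhelming probability. We deduce this from equilibrium estimates by conditioning on the exteriors of much smaller boxes, using the entropy production method of [GPV].
- *Propagation across scales.* A small concave correction of a macroscopic barrier absorbs the homogenization error at every distance from the contact line. The local rule then controls the whole evolution.

The passage to the limit follows the barrier approach to front propagation of Barles and Souganidis [BS].

*Notation.* The positive constants $c,C$ may vary between occurrences. We write $r_\pm=\max\{\pm r,0\}$. The symbol $B_r(x)$ denotes a Euclidean ball or its set of lattice points. A *cylinder* is a compact set $\mathcal C=\overline O\times[t_1,t_2]$ with $O$ open, and $\partial_p\mathcal C$ is its parabolic boundary.

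### 1.1 The free boundary problem

The surface tension, normalized by $\sigma(0)=0$, is even and of class $C^2$, with $cI\le D^2\sigma\le CI$ [FSp, DGI, AW]. Hence $\frac{d}{da}\Upsilon(ae)\ge ca$ for $a>0$ and every unit vector $e$.

A *test function* on $\mathcal C$ has the form $\psi=f_+-\gamma f_-$, where $f$ and $\gamma>0$ are smooth near $\mathcal C$ and $\nabla f\neq0$ on $\{f=0\}$. It is an *upper barrier* if
$$\mathcal Lf>0\text{ on }\{f\ge0\},\qquad\mathcal L(\gamma f)>0\text{ on }\{f\le0\},\qquad\Upsilon(\nabla f)-\Upsilon(\gamma\nabla f)<AQ\text{ on }\{f=0\}.$$
It is a *lower barrier* if the three inequalities are reversed, and a *classical solution* if they are equalities.

A bounded upper semicontinuous function $u$ on $\mathbb T^d\times[0,\infty)$ is a (viscosity) *subsolution* of (1.3) if, for every upper barrier, $u<\psi$ on $\partial_p\mathcal C$ implies $u<\psi$ on $\mathcal C$. *Supersolutions* are defined symmetrically. Reversing the signs of the height and of $A$ exchanges the two notions. It also preserves the class of models (1.2).

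### 1.2 Main results

Throughout, the initial configurations are deterministic, and $h^N(\cdot,0)$ converges uniformly to a continuous function, called the *datum*. Define
$$\overline u(y,t)=\limsup_{N\to\infty,\ (y',t')\to(y,t)}h^N(y',t'),\qquad\underline u(y,t)=\liminf_{N\to\infty,\ (y',t')\to(y,t)}h^N(y',t').$$
The first theorem identifies the macroscopic equation. It needs no regularity of the free boundary.

**Theorem 1.1.** *For every datum $u_0$, almost surely $\overline u$ is a subsolution of (1.3), $\underline u$ is a supersolution, and $\overline u(\cdot,0)=\underline u(\cdot,0)=u_0$.*

In particular the lattice causes no contact angle hysteresis, and $W$ enters the equation only through $A$. The second theorem gives convergence to a deterministic limit.

**Theorem 1.2.**

(i) *Let $u_0\in C(\mathbb T^d)$ and $A_0\in\mathbb R$. For all but countably many $s\in\mathbb R$, problem (1.3) with $A=A_0-s$ and datum $u_0+s$ has a unique solution $u$, in the sense that all subsolutions with this datum lie below $u$ and all supersolutions lie above $u$ almost everywhere. For these parameters, almost surely*
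$$h^N\to u\quad\text{in }L^p(\mathbb T^d\times[0,S])\quad\text{for all }p,S<\infty.$$

(ii) *Suppose that $Q$ and $D^2\sigma$ are locally Lipschitz; the latter holds for quadratic $V$. If (1.3) has a classical solution $u$ on $\mathbb T^d\times[0,S]$ with the given datum, then $h^N\to u$ uniformly there, almost surely.*

Exceptional parameters in (i) cannot be avoided, because for some data the evolution is not determined by the macroscopic initial profile (Remark 4.2). We do not prove generic uniqueness with $A$ held fixed. We also leave out $d=1$, since we quote the homogenization estimate of [AD] only for $d\ge2$.

Section 2 establishes the local rule and the propagation estimate. Theorems 1.1 and 1.2 are proved in Sections 3 and 4. The Appendix states the known results that we use.

## 2 Local motion of the contact line

Lemmas 2.4 and 2.5 are the results of this section needed for Theorem 1.1.

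*Notation.* Here we replace $Q(x/N)$ in (1.1) and (1.2) by arbitrary coefficients $q_x\in[0,\max Q]$. The *free* model has $q_x=0$. All estimates are asserted for sufficiently large values of the scale parameters.

### 2.1 Equilibrium estimates

Let $D\subset\mathbb R^d$ be bounded, open and convex, and let $g\in C_c^\infty(\mathbb R^d)$. Let $\mu_n$ be the Gibbs measure on $\Lambda_n=nD\cap\mathbb Z^d$ with $\varphi=ng(\cdot/n)$ outside $\Lambda_n$. Put $h^n(y)=\varphi(\lfloor ny\rfloor)/n$.

Set $W_\infty(z)=W(\pm1)$ for $\pm z>0$, and $W_\infty(0)=\min W$. Define
$$E_q(h)=\int_D\sigma(\nabla h)+qW_\infty(h),\qquad h\in g+H^1_0(D).$$

**Lemma 2.1.**

(i) *There is $\alpha_0>0$ such that, with $\mu_n$-probability at least $1-e^{-cn}$, we have $|\varphi|\le Cn$ and $|\varphi(x)-\varphi(y)|\le Cn(|x-y|/n)^{\alpha_0}$ on $\Lambda_n$.*

(ii) *Given $q$ and $\delta>0$, there is $\eta>0$ with the following property. If all $|q_x-q|\le\eta$, then with probability at least $1-e^{-cn^d}$, $h^n$ is within $\delta$ in $L^2(D)$ of a minimizer of $E_q$.*

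*Proof.* (i) We show that $\varphi$ is an almost minimizer and then argue as in deterministic regularity theory (cf. [GG]).

Fix $x\in\Lambda_n$ and an integer $s\le Cn$, and let $S=B_s(x)\cap\Lambda_n$. Let $z$ minimize $\sum V(\nabla z)$ among functions equal to $\varphi$ off $S$, and put $\mathcal D=\sum|\nabla(\varphi-z)|^2$. Given $\varphi$ off $S$, the energy lies, up to a constant, between $c_-\mathcal D/2-C|S|$ and $c_+\mathcal D/2+C|S|$. Scaling the Gaussian integrals gives $\mathbb E\exp(c_-\mathcal D/4)\le e^{C|S|}$. So with probability at least $1-e^{-cn}$,
$$\mathcal D\le Cs^d+n\quad\text{for all }x\text{ and }s.$$

Let $\mathcal E(s)$ be the sum of $|\nabla\varphi|^2$ over the edges in $B_s(x)$. The case $S=\Lambda_n$ gives $\mathcal E(Cn)\le Cn^d$. The function $z$ is harmonic in $S$ for the conductances $V'(\nabla z)/\nabla z\in[c_-,c_+]$. Proposition A.4(i) therefore yields
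$$\mathcal E(\theta s)\le C\theta^{d-2+2\alpha_1}\mathcal E(s)+C(s^d+n).$$
Fix $\alpha_0<\min\{\alpha_1,1/2\}$ and iterate with $\theta$ small. We get $\mathcal E(s)\le Cs^{d-2+2\alpha_0}n^{2-2\alpha_0}$ for $1\le s\le Cn$. Morrey's lemma gives the Hölder bound, and the boundary condition then gives $|\varphi|\le Cn$.

(ii) Changing the coefficients by $\eta$ changes probabilities by a factor at most $e^{C\eta n^d}$, so we may take $q_x=q$. Up to $o(n^d)$, the self potential in (1.1) equals $qn^d\int_DW(nh^n)$.

Choose Lipschitz functions $w_j\uparrow W_\infty$. Since $W\ge W_\infty(0)$, we have $W(nz)\ge w_j(z)-o(1)$ uniformly in $z$, for each $j$. Apply Proposition A.2 and Varadhan's lemma, and let $j\to\infty$. Up to a normalization independent of $F$, the weight of a closed set $F\subset L^2(D)$ is then at most $\exp(-n^d(\inf_FE_q-o(1)))$.

If $\{h=0\}$ is null, then $\int W(nh')\to\int W_\infty(h)$ as $n\to\infty$ and $h'\to h$. So the total weight is at least $\exp(-n^d(E_q(h)+o(1)))$. Such functions $h$ approximate $\min E_q$. Indeed, if $A\ge0$, subtract $\delta'\operatorname{dist}(\cdot,\partial D)$ from a minimizer. This does not increase $W_\infty(h)$, and it makes the zero set null for almost every $\delta'>0$. If $A<0$, add this function instead.

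Since $E_q$ has compact sublevel sets in $L^2(D)$, the claim follows. ∎

### 2.2 Receding profiles

Let $P(y)=a(y\cdot e)_+-b(y\cdot e)_-$, with $a\ge0$, $b>0$ and $|e|=1$. We call the pair $(P,q)$ *receding* if
$$\Upsilon(ae)-\Upsilon(be)<Aq.$$

**Lemma 2.2.** *For a receding pair there are a convex domain $D$ with $0\in D\subset B_2(0)$, a function $g\in C_c^\infty$, numbers $\varepsilon,\eta>0$, and an upper barrier $\psi$ on $\overline D\times[0,1]$ for $Q\equiv q$, such that:*

(i) *$\psi>P+2\varepsilon$ on the parabolic boundary, $\psi(0,1)<0$, and $g>P+2\varepsilon$ on $\partial D$.*

(ii) *If all $|q_x-q|\le\eta$, then with $\mu_n$-probability at least $1-e^{-cn}$,*
$$\varphi\ge n\big(\psi(\cdot/n,1)+\varepsilon\big)\ \text{ on }\Lambda_n,\qquad\varphi(0)\le-2\varepsilon n.$$

*Proof.* **Step 1: Construction.** Choose $b'\in(0,b)$ and $a'>a$ with $\Upsilon(a'e)-\Upsilon(b'e)=Aq$. Let $y'$ be the component of $y$ orthogonal to $e$, and put
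$$p(r)=a'r_+-b'r_-,\qquad\Gamma_\pm(r)=p\big(r\mp M\kappa(|r|+r^2)\big),\qquad\Xi(y)=y\cdot e+\kappa|y'|^2,$$
where $M\kappa\le1/100$.

Consider $\Gamma_+(\Xi-s)$ on the set where $|y'|\le1$ and $|\Xi-s|\le1$. In each phase, $\operatorname{div}D\sigma$ of its gradient is at most $(C-cM)\kappa$. On its zero set the one-sided gradients are $a'(1-M\kappa)\nabla\Xi$ and $b'(1+M\kappa)\nabla\Xi$, so the jump of $\Upsilon$ is at most $Aq+(C-cM)\kappa$.

Fix $M$ large. Then $\Gamma_+(\Xi-s)$ is an upper barrier, even if $s$ varies in time at speed $\kappa$. Likewise $\Gamma_-(\Xi-s)$ is a lower barrier. Let $\tau=1/(100M)$, take $\kappa$ sufficiently small, and set
$$D=\{|y'|<1,\ |y\cdot e|<\tau\},\qquad\psi(y,t)=\Gamma_+\big(\Xi(y)-\kappa(t-\tfrac15)\big),\qquad S_j=p(\Xi-j\kappa/100).$$

The functions $S_j$ decrease strictly in $j$. For $|j|\le100$ we have $|\Xi-j\kappa/100|\le2\tau$ on $\overline D$, and therefore
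$$S_{j+4}\le\Gamma_\pm(\Xi-j\kappa/100)\le S_{j-4}.\tag{2.1}$$
For $j<0$ we have $S_j>P$ on $\overline D$. For $j<100$ we have $S_j>P$ on $\partial D$: use $|y'|=1$ on the side, and $a'>a$, $b'<b$, $\kappa\ll\tau$ on the two ends.

By (2.1), $\psi>P$ on the parabolic boundary and $\psi(\cdot,1)\le S_{76}$. Choose $g$ with $S_{55}\le g\le S_{45}$ on $\overline D$. Then (i) holds for small $\varepsilon$.

**Step 2: Location of the minimizers.** We claim that every minimizer $h$ of $E_q$ satisfies
$$S_{64}\le h\le S_{36}.\tag{2.2}$$
Truncation shows that $p(-2\tau)\le h\le p(2\tau)$. We now use the classical calibration by a foliation (cf. [ABD]). Put
$$\xi(y,z)=\Gamma_+'(\Gamma_+^{-1}(z))\nabla\Xi(y).$$
At $z=0$, take the limit from a side on which $W_\infty=W_\infty(0)$. Define
$$X(y,z)=\int_0^zD\sigma(\xi(y,z'))\,dz',\qquad Y(y,z)=qW_\infty(z)-\Upsilon(\xi(y,z))-\operatorname{div}_yX(y,z).$$
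Convexity of $\sigma$ gives
$$\sigma(\nabla h)+qW_\infty(h)\ge\operatorname{div}[X(y,h(y))]+Y(y,h(y)).$$
Equality holds almost everywhere if $h$ is replaced by a leaf $\Gamma_+(\Xi-s)$.

For $z\ne0$, $\partial_zY$ equals $-\operatorname{div}D\sigma$ of the gradient of the leaf through $(y,z)$, which is positive. At $z=0$, $Y$ jumps by
$$Aq-\Upsilon(\xi(y,0+))+\Upsilon(\xi(y,0-))>0.$$
Thus $Y$ is strictly increasing in $z$.

The leaf $l=\Gamma_+(\Xi-0.4\kappa)$ lies above $g$, so $\min\{h,l\}$ is admissible, and
$$0\ge E_q(h)-E_q(\min\{h,l\})\ge\int_{\{h>l\}}Y(y,h)-Y(y,l).$$
Hence $h\le l\le S_{36}$. The same argument with $\Gamma_-(\Xi-0.6\kappa)$ gives the lower bound in (2.2).

**Step 3.** Decrease $\varepsilon$ so that $S_{64}>S_{76}+2\varepsilon$ on $\overline D$ and $S_{36}(0)<-3\varepsilon$. By Lemma 2.1(i), a violation of (2.2) by $h^n$ of size $\varepsilon$ at one site forces a violation of size $\varepsilon/2$ on a set of volume at least $c$. Lemma 2.1(ii) excludes this, and (ii) follows. ∎

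Fix the objects of Lemma 2.2 for each receding pair. We say that *the rule for $(P,q)$ holds at $(x,t)$, with scale $n$ and lag $T$*, if
$$\varphi_{t'}\le P(\cdot-x)+\varepsilon n\ \text{ on }B_{3n}(x)\text{ for all }t'\in[t-T,t]\quad\Longrightarrow\quad\varphi_t(x)\le-\varepsilon n.\tag{2.3}$$

### 2.3 Propagation along a barrier

Away from the contact line we need a pointwise form of homogenization.

**Lemma 2.3.** *There is $\alpha\in(0,1/5)$ with the following property. Let $f$ have space-time $C^2$ norm at most $K$ near $\overline{B_1(0)}\times[-1,0]$, and suppose $\mathcal Lf\ge0$. Let $\Theta(x,t)=\mathrm{const}+rf(x/r,t/r^2)$. Let $\hat\varphi$ be the free dynamics on $B_r(0)\times[-r^2,0]$ with initial and boundary values $\Theta$. For $r\ge r_0(K)$, with probability at least $1-e^{-r^\alpha}$,*
$$\min\Theta-2\sqrt r\le\hat\varphi\le\max\Theta+2\sqrt r,\qquad\hat\varphi_t(0)\le\Theta(0,t)+r^{1-2\alpha}\quad(-1\le t\le0).$$

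*Proof.* Let $Z$ be the stationary free dynamics in $B_r(0)$ with zero boundary values and the same noise. By the Brascamp–Lieb inequality, each $Z_t(x)$ is centered and sub-Gaussian with variance parameter $C\log r$. A union bound over integer times, with Gronwall's lemma in between, gives $|Z|\le\sqrt r$ with probability at least $1-e^{-\sqrt r}$.

The difference $\hat\varphi-Z$ solves a linear parabolic equation with conductances in $[c_-,c_+]$. The maximum principle gives the first assertion.

Suppose the second assertion fails. By Proposition A.4(ii), $\hat\varphi-\Theta\ge r^{1-2\alpha}/2$ on a parabolic cylinder of radius $cr^{1-2\alpha/\alpha_1}$. The rescaled $L^2$ norm of $(\hat\varphi-\Theta)_+$ is then at least $cr^{-2\alpha-(d+2)\alpha/\alpha_1}$. But the solution of $\mathcal Lu=0$ with data $f$ lies below $f$. For small $\alpha$, Proposition A.3 shows that this has probability at most $e^{-r^{1/5}}$. ∎

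Let $\psi$ be an upper barrier on $\mathcal C$. Write $\Psi(x,t)=R\psi(x/R,t/R^2)$, and let $\mathcal C_R$ be the corresponding microscopic cylinder. Its *layer* consists of the points within distance $4n$ of the lateral boundary or within time $T\ge1$ of the bottom.

**Lemma 2.4.** *Let a number $\eta(P,q)>0$ be given for every receding pair. There is a finite set $\mathcal P$ of receding pairs, with each $q$ a value of $Q$, for which the following holds.*

*Fix $c_0>0$, and let $n\to\infty$, $R/n\to\infty$ and $T/(nR)\to0$. Let $\varphi$ solve (1.2) in $\mathcal C_R$, possibly with downward reflection at a ceiling. Outside an event of probability $R^Ce^{-cn^\alpha}$, the two conditions*

(a) *$\varphi\le\Psi-c_0R$ on the layer,*

(b) *for each $(P,q)\in\mathcal P$, the rule holds at every $(x,t)$ off the layer with $|Q(x/R)-q|\le\eta(P,q)$,*

*imply that $\varphi\le\Psi+Cn^\alpha R^{1-\alpha}$ on $\mathcal C_R$.*

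*Proof.* At each zero $(y,t)$ of $\psi$, the spatial tangent profile and $Q(y)$ form a receding pair. By compactness there is a finite family $\mathcal P$ such that each zero has a $(P,q)\in\mathcal P$ with $|Q(y)-q|\le\eta(P,q)/2$ and with tangent profile within $\varepsilon(P,q)/4$ of $P$ on $B_3(0)$.

For a small fixed $\delta>0$, put
$$F(z)=z+\delta^2n^\alpha(n+|z|)^{1-\alpha}.$$
We show that $\varphi<F(\Psi)$. Otherwise let $t$ be the first time at which equality holds, at a site $x$. By (a), $(x,t)$ is off the layer.

*Contact near the zero level.* Suppose $|\Psi(x,t)|\le\delta n$. Over the lag, $\Psi$ varies by at most $CT/R=o(n)$. By Taylor's formula, some $(P,q)\in\mathcal P$ to which (b) applies satisfies
$$\varphi\le F(\Psi)\le P(\cdot-x)+(\varepsilon/4+C\delta+o(1))n\quad\text{on }B_{3n}(x)\times[t-T,t].$$
For small $\delta$, the rule gives $\varphi_t(x)\le-\varepsilon n<\Psi(x,t)$. This is a contradiction.

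*Contact away from the zero level.* In the remaining case let $k=\lceil t\rceil$, so that $s:=|\Psi(x,k)|\ge\delta n/2$. Put $r=\lfloor c_1s\rfloor$ and $m=c_2n^\alpha s^{1-\alpha}$, where $c_1$ and then $c_2$ will be chosen small. On $\mathcal K=B_r(x)\times[k-r^2,k]$, the function $\Psi$ has constant sign and $s/2\le|\Psi|\le2s$. Define
$$\Theta(z,t')=F(\Psi(z,t'))-m\Big(1-\frac{|z-x|^2+k-t'}{r^2}\Big).$$

On $\mathcal K$ we have $|\nabla\Theta-\nabla\Psi|\le C\delta^2$ and $F''(\Psi)\le-c(\delta)n^\alpha s^{-1-\alpha}$. The barrier inequalities are strict and $D^2\sigma$ is continuous. Hence, for small $\delta$,
$$\mathcal L\Theta\ge\frac cR+c(\delta)n^\alpha s^{-1-\alpha}|\nabla\Psi|^2-\frac{Cm}{r^2}.$$
At each point either $|\nabla\Psi|\ge c$, or $s\ge cR$. In the second case $n^\alpha s^{-1-\alpha}=o(1/R)$. So $\mathcal L\Theta\ge0$ if $c_2$ is small. After subtracting a constant and rescaling by $r$, $\Theta$ has uniformly bounded $C^2$ norm.

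The function $\Theta$ is deterministic given $(x,k)$, and there are at most $CR^{d+2}$ such pairs. We may therefore assume the conclusions of Lemma 2.3 for all the corresponding free dynamics $\hat\varphi$, driven by the same noise as $\varphi$. (Extend the Brownian motions beyond $\mathcal C_R$ where needed.)

In particular $|\hat\varphi-F(\Psi)|\le Cr$ on $\mathcal K$. For small $\delta$ and $c_1$ this has two consequences. First, $|\hat\varphi|>1$, so $\hat\varphi$ also solves (1.2). Second, $\hat\varphi\ge\Psi-c_0R$, so $\hat\varphi\ge\varphi$ where $\mathcal K$ meets the layer.

On $\partial_p\mathcal K\cap\mathcal C_R$ we have $\hat\varphi=\Theta\ge F(\Psi)\ge\varphi$ up to time $t$. Proposition A.1 now gives
$$\varphi_t(x)\le\hat\varphi_t(x)\le F(\Psi(x,t))-m/2+r^{1-2\alpha}<F(\Psi(x,t)),$$
again a contradiction. ∎

### 2.4 The main lemma

For a large integer $L$, put
$$T_0=\lceil\exp(L^{\alpha/6})\rceil,\qquad T=T_0^2,\qquad\ell=\lfloor L^{\alpha/(7d)}\rfloor.$$
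The point of the next lemma is that the inverse of the failure probability is far larger than the lag.

**Lemma 2.5 (The main lemma).** *For each receding pair $(P,q)$ there are $\eta,c>0$ with the following property. Suppose $|q_z-q|\le\eta$ on $B_{3L}(x)$, and let $k\ge1$ be an integer. With probability at least $1-e^{-cL}$, the rule with scale $L$ and lag $T$ holds at $(x,t)$ for all $t\in[k+T-1,k+T]$.*

*Proof.* Take $x=0$, and let $D,g,\psi,\varepsilon$ be as in Lemma 2.2. Let $X$ be the dynamics in $\Lambda_L$ with initial and boundary values $P+\varepsilon L$, reflected downward at the ceiling $P+\varepsilon L$. Its reversible measure $\nu$ is the Gibbs measure conditioned to lie below the ceiling. In Steps 1 and 2 we find a deterministic $s\le T_0$ such that
$$\mathbb P\big(X_s\le L(\psi(\cdot/L,1)+\varepsilon)\text{ on }\Lambda_L\big)\ge\tfrac12.\tag{2.4}$$

**Step 1: Local equilibrium.** Let $f_t$ be the density of $X_t$ relative to $\nu$, and let $I(t)=\int|\nabla f_t|^2/f_t\,d\nu$.

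By Girsanov's formula, $(X_t)_{t\le1}$ has relative entropy at most $L^C$ with respect to independent reflected Brownian motions. Their Lebesgue density at time one is at most one. Also $\mathbb E|X_1|^2\le L^C$. It follows that $\int f_1\log f_1\,d\nu\le L^C$, and entropy dissipation gives $\int_1^\infty I(t)\,dt\le L^C$. Hence some interval $J=[s-L^2-1,s]\subset[1,T_0]$ satisfies
$$\int_JI(t)\,dt\le L^C/T_0.\tag{2.5}$$

Let $S\subset\Lambda_L$ have diameter at most $4\ell$, and condition $\nu$ on the heights outside $S$. Apart from the self potential, the resulting measure is uniformly log-concave on a convex set, with constant $c\ell^{-2}$. By the Bakry–Émery and Holley–Stroock criteria, it satisfies a logarithmic Sobolev inequality with constant $e^{C\ell^d}$.

Now resample $X_t$ in $S$ from this conditional measure. By Pinsker's inequality, the law of $X_t$ changes by at most $e^{C\ell^d}\sqrt{I(t)}$ in total variation.

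**Step 2: Proof of (2.4).** Let $\{(P_i,q)\}$ be the finite family that Lemma 2.4 assigns to $\psi$, with $Q\equiv q$. Let $D_i,g_i,\varepsilon_i$ be the associated objects. Choose $\eta$ so that Lemma 2.2(ii) applies to all these pairs and to $(P,q)$.

Call a time $t$ *bad* if, for some $i$ and some site $z$ at distance at least $4\ell$ from the boundary,
$$X_t\le P_i(\cdot-z)+\varepsilon_i\ell\ \text{ on }B_{3\ell}(z),\qquad X_t(z)>-2\varepsilon_i\ell.$$
Under the first condition, the boundary values of $S=z+(\ell D_i\cap\mathbb Z^d)$ lie below $\ell g_i((\cdot-z)/\ell)$. The conditional measure in $S$ is then dominated by the corresponding $\mu_\ell$, by Proposition A.1. Step 1 and Lemma 2.2(ii) give
$$\mathbb P(t\text{ is bad})\le L^C\big(e^{-c\ell}+e^{C\ell^d}\sqrt{I(t)}\big).$$
Since $\ell^d\le L^{\alpha/7}$, (2.5) shows that the bad times in $J$ have total length less than $1/L$, with probability tending to one.

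With probability tending to one, moreover, no Brownian motion in $\Lambda_L$ oscillates by more than one on a subinterval of $J$ of length $1/L$. The drift of a height above $-L$ is at most $CL$, because of the ceiling. Thus $X_{t'}(z)\le-2\varepsilon_i\ell$ implies $X_t(z)\le-\varepsilon_i\ell$ for $t\in[t',t'+1/L]\cap J$.

Each $t\in[s-L^2,s]$ is preceded within $1/L$ by a time which is not bad. So all the rules for $(P_i,q)$ hold on this interval, with scale $\ell$ and lag one. The ceiling and Lemma 2.2(i) give condition (a) of Lemma 2.4, with $c_0=\varepsilon/2$. That lemma, applied with $n=\ell$ and $R=L$, proves (2.4).

**Step 3: Repeated trials.** Start a copy of $X$ at each time $k+jT_0$, $0\le j<L$, and run it for time $s$ with the noise of $\varphi$. These trials are independent. With probability at least $1-2^{-L}$, one of them realizes the event in (2.4).

Let $Y$ be the stationary dynamics with law $\mu_L$, started at time $k$ and driven by the same noise. By Lemma 2.2(ii), with probability at least $1-Le^{-cL}$ we have $Y\ge L(\psi(\cdot/L,1)+\varepsilon)$ at the end of every trial.

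The times in $[k,k+T]$ at which $Y(0)>-2\varepsilon L$ or $\max|Y|>CL$ have expected total length at most $Te^{-cL}$. Markov's inequality, Gronwall's lemma and the oscillation argument of Step 2 therefore give
$$Y_t(0)\le-\varepsilon L\quad\text{for all }t\in[k+1,k+T],$$
except with probability $L^CTe^{-cL}\le e^{-cL/2}$.

Suppose these events occur, and that the hypothesis of (2.3) holds at some $t\in[k+T-1,k+T]$. Then $\varphi$ stays below the ceiling during $[k,t]$, so it lies below every trial. At the end of a successful trial, $\varphi\le Y$ on $\Lambda_L$. This ordering persists until time $t$, since $P+\varepsilon L\le Lg(\cdot/L)$ on the boundary. Hence $\varphi_t(0)\le-\varepsilon L$. ∎

## 3 Proof of Theorem 1.1

By the sign symmetry it suffices to treat $\overline u$. Take $L=\lceil(\log N)^{3/\alpha}\rceil$, so that $T=\exp(O(\sqrt{\log N}))$.

Fix an upper barrier $\psi$ on $\mathcal C$, and a number $c_0>0$. Apply Lemma 2.4 with $n=L$ and $R=N$, taking for $\eta(P,q)$ half the value in Lemma 2.5. A union bound shows that condition (b) fails with probability at most $N^Ce^{-cL}$. This and $N^Ce^{-cL^\alpha}$ are summable in $N$. By the Borel–Cantelli lemma, almost surely for all large $N$,
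$$\varphi\le\Psi-c_0N\text{ on the layer}\quad\Longrightarrow\quad\varphi\le\Psi+o(N)\text{ on }\mathcal C_N.\tag{3.1}$$

### 3.1 The initial condition

**Lemma 3.1.** *Let $\tilde u\in C^\infty(\mathbb T^d)$ have $0$ as a regular value, and let $\delta>0$. For some $t_1>0$ there is an upper barrier $\psi$ on $\mathbb T^d\times[0,t_1]$ with $|\psi-\tilde u|\le\delta$.*

*Proof.* Choose a continuous $\Gamma$ with $\Gamma(r)=r$ for $r\ge0$. On $(-\infty,0]$, let it be smooth, with $\Gamma'>0$ and $|\Gamma(r)-r|\le\delta/2$. Put $\psi=\Gamma(\tilde u+Kt)$. Taking $\Gamma'(0-)$ large gives the jump inequality. Taking $K$ large then gives the inequalities in the two phases. Finally take $t_1$ small. ∎

Almost surely for large $N$, all the Brownian motions are bounded by $T$ on $[0,T]$. For smooth $u_1>u_0$, the function
$$Nu_1(x/N)+\sqrt2\beta_t(x)+CTt$$
is then a supersolution of (1.2) up to time $T$. Since $T^2=o(N)$, we obtain $\varphi_t\le Nu_0(\cdot/N)+o(N)$ for $t\le T$.

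Thus (3.1) applies to each barrier on the whole torus which starts strictly above $u_0$. The barriers $\max(u_0)_++\delta(1+t)$ bound $\overline u$ from above. The barriers of Lemma 3.1, with $\tilde u$ approaching $u_0$ from above, give $\overline u(\cdot,0)\le u_0$. The reverse inequality is immediate.

### 3.2 Comparison with barriers

The barrier conditions are open in the $C^2$ topology on $(f,\gamma)$. Almost surely, (3.1) holds simultaneously for all rational $c_0$, for all cylinders with rational times whose base is the torus or a finite union of rational balls, and for a countable dense set of barriers on each such cylinder.

Suppose $\overline u<\psi$ on $\partial_p\mathcal C$. By semicontinuity, this holds with a uniform margin near $\partial_p\mathcal C$. Shrink $\mathcal C$ slightly at the side and bottom, and extend it slightly at the top, to get a cylinder of the countable family. On it choose a barrier $\psi'<\psi$ of the family, close to $\psi$.

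By the definition of $\overline u$, the hypothesis of (3.1) holds for $\psi'$ and all large $N$. Hence $\overline u\le\psi'<\psi$ in the interior of the new cylinder. It follows that $\overline u<\psi$ on all of $\mathcal C$. ∎

## 4 Proof of Theorem 1.2

### 4.1 A comparison principle

For the one-phase problem with the Laplacian, comparison for strictly separated data is due to Kim [Ki]; see also [AFS]. We use the same geometric idea of a first contact between tangent balls. A gap in the parameter $A$ supplies the strictness needed in the quasilinear setting.

**Proposition 4.1.** *Let $u$ be a subsolution for $A_1$ and $v$ a supersolution for $A_2<A_1$. If $u(\cdot,0)<v(\cdot,0)$, then $u<v$ everywhere.*

*Proof.* We use two elementary facts, together with their counterparts for $v$.

First, testing with barriers that do not vanish shows that $u$ is a viscosity subsolution of $\mathcal Lu=0$ in the open set $\{u<0\}$. It also shows that $u_+$ is a subsolution everywhere.

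Second, Lemma 3.1 gives the following property:

(S) If $u(\cdot,t')\le m$ on a ball, then $u\le m+\delta$ on any smaller concentric ball for a further time which does not depend on $t'$.

**Step 1: A first contact must involve the zero level.** Let $\tilde v$ be a space-time translate of $v$. Suppose that $u<\tilde v$ just before time $t_0$, and that
$$\mathcal T=\{x:u(x,t_0)\ge\tilde v(x,t_0)\}\neq\emptyset.$$
We claim that $u\ge0\ge\tilde v$ at some point of $\mathcal T\times\{t_0\}$.

Otherwise $\mathcal T$ splits into two disjoint compact sets, on which $\tilde v>0$ and $u<0$ respectively. Suppose the first is nonempty. Surround it by a short cylinder on which $\tilde v>0$ and on whose parabolic boundary $u_+<\tilde v$. Proposition A.5(i) gives $u_+<\tilde v$ inside, a contradiction. The second set is treated symmetrically.

**Step 2: The separation cannot jump to zero.** Define the lower semicontinuous function
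$$\mathfrak d(t,s)=\min\big\{\rho,\ \inf\{|x-y|:u(x,t)\ge v(y,s)\}\big\}.$$
Take $\rho>0$ so small that $\mathfrak d(0,0)=\rho$, and that $A_1Q(x)>A_2Q(y)$ whenever $|x-y|\le\rho$. It suffices to show that $\mathfrak d(t,t)>\rho/2$ for all $t$. Suppose instead that $t^*>0$ is the first time with $\mathfrak d(t^*,t^*)\le\rho/2$.

We claim that $\mathfrak d(t^*,t^*)>0$. If not, Step 1 gives $x$ with $u(x,t^*)\ge0\ge v(x,t^*)$. Either $A_1>0$ or $A_2<0$, so by symmetry assume $A_1>0$. Let $B$ be the closed ball of radius $\rho/5$ about $x$. Then
$$\max_Bu(\cdot,t)<\min_Bv(\cdot,t)\quad\text{for }t<t^*.$$

If $v>0$ on $B\times[t_1,t^*)$ for some $t_1<t^*$, compare $v$ with $ce^{-Kt}(\rho^2/25-|y-x|^2)_+^2$. Together with (S), this gives $v(x,t^*)>0$, which is false. So there are $t_k\uparrow t^*$ with $u(\cdot,t_k)<0$ on $B$.

On $\overline{B_{\rho/10}(x)}\times[t_k,t^*]$, consider $af_+-bf_-$, where
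$$f(y,t)=|y-x|^2+K(t-t_k)-\rho^2/400.$$
Fix $K$ large and $a>0$ small. Since $A_1\min Q>0$, this is an upper barrier for every $b>0$ and all large $k$. By (S), it exceeds $u$ on the lateral boundary for large $k$. For small $b$ it also exceeds $u$ at time $t_k$. Hence $u(x,t^*)<0$, and this contradiction proves the claim.

**Step 3: Tangent balls.** Choose $t^\sharp>t^*$ with $\mathfrak d(t,t)>0$ on $[0,t^\sharp]$. Minimize
$$\mathfrak d(t,s)+K(t-s)^2+\frac{\kappa}{t^\sharp-t},\qquad0\le t<t^\sharp,\quad s\ge0,$$
where $\kappa>0$ is so small that the minimum is below $3\rho/4$. For large $K$, lower semicontinuity shows that a minimizer satisfies $t_0,s_0>0$ and $r_0:=\mathfrak d(t_0,s_0)\in(0,\rho)$.

Let $z=y-x$ for a pair realizing $r_0$, and put $\tilde v(x,t)=v(x+z,t+s_0-t_0)$. Minimality gives $\mathfrak d(t_0-h,s_0-h)>r_0$ for small $h>0$. So $u<\tilde v$ just before $t_0$. By Step 1, there is $x_0$ with $u(x_0,t_0)\ge0\ge\tilde v(x_0,t_0)$.

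Minimality also gives
$$\mathfrak d(t,s_0)\ge r_0-C|t-t_0|,\qquad\mathfrak d(t_0,s)\ge r_0-C|s-s_0|$$
for $t$ near $t_0$ and $s$ near $s_0$. Move $(x_0,t_0)$ to the origin and set $e=-z/r_0$. For small $|t|$ we obtain
$$u(\cdot,t)<0\text{ on }B_{r_0-C|t|}(-r_0e),\qquad\tilde v(\cdot,t)>0\text{ on }B_{r_0-C|t|}(r_0e).$$

Let $\omega=|x+r_0e|-r_0-2Ct$ for $t\le0$. If $M$ is large, every positive multiple of $1-e^{-M\omega}$ is a supersolution of $\mathcal Lw=0$ on the annulus $\{|\omega|\le r_0/2\}$, for small $|t|$. Compare a large multiple with $u_+$ on $\{\omega\ge0\}$, and a small multiple with $u$ on $\{\omega\le0\}$. Argue likewise for $\tilde v$. Writing $x_1=x\cdot e$, we find for small $R$, on $B_R(0)\times[-R^2,0]$,
$$u\le C(x_1)_+-c(x_1)_-+CR^2,\qquad\tilde v\ge c(x_1)_+-C(x_1)_--CR^2.\tag{4.1}$$

**Step 4: Slopes.** For a large fixed $C_1$, $\tilde v$ is positive on the closure of
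$$H=\{|x|<R,\ x_1>C_1R^2\}\times(-R^2,-h),\qquad0<h\ll R^3.$$
There $u_+\le\min\{\tilde v,C(x_1+R^2)\}$. The left side is upper semicontinuous and the right side is lower semicontinuous, so a continuous function lies between them. Solve $\mathcal Lw=0$ in $H$ with this function as boundary data. Then $u_+\le w\le\tilde v$ in $H$.

We have $0\le w\le CR$, and $w=O(R^2)$ on the flat side. By comparison, $w$ is within $O(R^2)$ of a nonnegative solution which vanishes on that side. Apply Proposition A.5(ii) at the scale $r=R^{3/2}$. It gives $w=ax_1+o(r)$ within parabolic distance $4r$ of the origin, for some $a\in[0,C]$, uniformly in $h$.

In the opposite half-cylinder we similarly insert a solution between $u$ and $\min\{\tilde v,0\}$. Its slope is some $b\in[0,C]$. On the strip $|x_1|\le C_1R^2$ we use (4.1).

Let $h\to0$, use (S) at the top time, and pass to a sequence $R\to0$ along which the slopes converge. Write $P_{a,b}=a(x_1)_+-b(x_1)_-$. Together with (4.1), we obtain
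$$u\le P_{a,\max\{b,c\}}+o(r),\qquad\tilde v\ge P_{\max\{a,c\},b}-o(r)\quad\text{on }B_{3r}(0)\times[-r^2,0].$$

Suppose $\Upsilon(ae)-\Upsilon(be)<A_1Q(x_0)$. Then the first profile, paired with $Q(x_0)$, is receding for $A_1$. Take $\psi$ from Lemma 2.2(i). For small $r$, the function $r\psi(x/r,1+t/r^2)$ is an upper barrier which exceeds $u$ on its parabolic boundary. This gives $u(0,0)<0$.

Otherwise $\Upsilon(ae)-\Upsilon(be)>A_2Q(x_0+z)$. The same argument applied to $-\tilde v$ gives $\tilde v(0,0)>0$. Both conclusions contradict the choice of $x_0$. ∎

### 4.2 Convergence

*Proof of Theorem 1.2(i).* For each rational $s'$, Theorem 1.1 provides a subsolution $\overline u^{s'}$ and a supersolution $\underline u^{s'}\le\overline u^{s'}$, with datum $u_0+s'$ and parameter $A_0-s'$. Fix one deterministic choice of each, and define
$$u^{s-}=\sup_{s'<s}\underline u^{s'},\qquad u^{s+}=\inf_{s'>s}\overline u^{s'}.$$
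By Proposition 4.1, every subsolution at parameter $s$ is at most $u^{s+}$, and every supersolution is at least $u^{s-}$. The same proposition gives $u^{s-}\le u^{s+}\le u^{\tilde s-}$ for $s<\tilde s$.

For each integer $S$, the open intervals $(\int u^{s-},\int u^{s+})$, with integrals over $\mathbb T^d\times[0,S]$, are therefore disjoint. So $u^{s-}=u^{s+}$ almost everywhere for all but countably many $s$.

For such $s$, Theorem 1.1 gives $u^{s-}\le\underline u\le\overline u\le u^{s+}$. Hence $h^N$ converges almost everywhere, and bounded convergence completes the proof. ∎

*Proof of Theorem 1.2(ii).* Write $u=f_+-\gamma f_-$. Put $\theta=\delta e^{Kt}$ and $\tilde f=f+\theta$, and define
$$\psi=f+\theta e^{-M\tilde f}\ \text{ on }\{\tilde f\ge0\},\qquad\psi=\gamma\big(f+\theta e^{M\tilde f}\big)\ \text{ on }\{\tilde f\le0\}.$$
For small $\delta$, both expressions are positive smooth multiples of $\tilde f$. So $\psi$ is a test function, and $\psi>u$.

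On $\{\tilde f=0\}$ its gradients are $(1-M\theta)\nabla f$ and $(1+M\theta)\gamma\nabla f$. The jump of $\Upsilon$ is thus at most $AQ+(C-cM)\theta$. In each phase, the Lipschitz continuity of $D^2\sigma$ gives $\mathcal L\psi\ge(c(M)K-C(M))\theta$.

Choose $M$ large, then $K$ large, then $\delta$ small. Then $\psi$ is an upper barrier, so $\overline u<\psi$. Letting $\delta\to0$ gives $\overline u\le u$. By symmetry $\underline u\ge u$, and uniform convergence follows. ∎

**Remark 4.2.** Let $A>0$, and let $u_0\ge0$ vanish on a ball but not identically. For the datum $u_0+s$ with $s>0$, $\underline u$ stays positive. It therefore dominates the solution of $\mathcal Lu=0$ with datum $u_0$, which is positive for $t>0$. For the datum $u_0-s$, the barrier in Step 2 above keeps $\overline u$ negative near the center of the ball, for a time independent of $s$. Letting $s=s_N\to0$ slowly produces two different evolutions from the same macroscopic datum.

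## A Appendix

### A.1 The ∇φ model

**Proposition A.1** (cf. [Fu]). *Consider two solutions of (1.2) on a finite set, driven by the same noise. If they are ordered initially and on the boundary, they remain ordered. This still holds if the lower one is reflected downward at a ceiling. It also holds if the upper one is so reflected, provided the lower one stays below that ceiling. Consequently, Gibbs measures increase stochastically with the boundary values, and decrease when conditioned to lie below a ceiling.*

The pathwise statements follow from Gronwall's lemma for the positive part of the difference. Letting time tend to infinity gives the last statement.

**Proposition A.2** ([DGI]; [FSa] for nonzero boundary values). *In the setting of §2.1 with $q_x=0$, $h^n$ satisfies a large deviation principle in $L^2(D)$ with speed $n^d$. The rate function is good. It equals $\int_D\sigma(\nabla h)$ minus its minimum on $g+H_0^1(D)$, and is infinite elsewhere.*

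**Proposition A.3** ([AD, Theorem 1.1]). *Let $f$ have $C^2$ norm at most $K$, and let $u$ solve $\mathcal Lu=0$ in $B_1(0)\times(-1,0)$ with parabolic boundary values $f$. Let $\hat\varphi$ be the free dynamics on $B_r(0)\times[-r^2,0]$ with data $rf(x/r,t/r^2)$. For $r\ge r_0(K)$,*
$$\mathbb P\Big(\big\|r^{-1}\hat\varphi_{r^2t}(\lfloor ry\rfloor)-u(y,t)\big\|_{L^2}>r^{-1/4}\Big)\le e^{-r^{1/5}}.$$

This is weaker than the cited theorem, which gives the rate $r^{-1/2}$ with Gaussian tails, up to a logarithm when $d=2$.

### A.2 Elliptic and parabolic equations

**Proposition A.4** (discrete De Giorgi–Nash–Moser estimates; see [De], [GOS]). *For conductances in $[c_-,c_+]$ there is $\alpha_1>0$ such that:*

(i) *If $z$ is harmonic in $B_s(x)\cap\Lambda_n$ and equals $ng(\cdot/n)$ outside $\Lambda_n$, then for $1/s\le\theta\le1/2$,*
$$\sum_{B_{\theta s}(x)}|\nabla z|^2\le C\theta^{d-2+2\alpha_1}\sum_{B_s(x)}|\nabla z|^2+Cs^d.$$

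(ii) *If $z$ solves the heat equation with time-dependent conductances on $B_r(0)\times[-r^2,0]$, then on the cylinder of half the radius,*
$$|z(x,t)-z(y,t')|\le C\Big(\frac{1+|x-y|+|t-t'|^{1/2}}r\Big)^{\alpha_1}\operatorname{osc}z.$$

Part (i) combines oscillation decay with the Caccioppoli and Poincaré inequalities. It holds up to the boundary because $D$ is convex and $g$ is Lipschitz.

**Proposition A.5.**

(i) ([CIL]) *On a cylinder, the difference between a viscosity subsolution and a supersolution of $\mathcal Lw=0$ is at most its maximum on the parabolic boundary. If the base is convex, the Dirichlet problem with continuous data has a continuous solution.*

(ii) (Krylov's boundary estimate; see [Wa]) *There is $\alpha_2>0$ with the following property. Let $\mathcal Lw=0$ in $(B_R(0)\cap\{x_1>0\})\times(-R^2,0]$, with $|w|\le KR$ and $w=0$ on $\{x_1=0\}$. Then for some $|a|\le CK$,*
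$$|w(x,t)-ax_1|\le CKR^{-\alpha_2}\big(|x|+|t|^{1/2}\big)^{1+\alpha_2}.$$
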